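# Gibbs measures for perfect matchings of non-bipartite plane graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ergodic Gibbs measures of the dimer model on a periodic bipartite plane graph were classified by Sheffield (Astérisque 304, 2005), and they form a two-parameter family. We treat periodic plane graphs that need not be bipartite, with arbitrary positive periodic weights. We prove that there is exactly one periodic Gibbs measure if and only if the graph is not a bipartite graph with some vertices expanded into finite odd subgraphs. A determinant in the proof can be read as joining the graph to its mirror image, which resembles the graphical condensation of Yan, Yeh and Zhang (Theoret. Comput. Sci. 349, 2005). As applications, we show that such graphs have no arctic phenomenon, and that all periodic Gibbs states of a periodic plane Ising model with couplings of any signs agree on even observables.

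## 1. Introduction

In what follows, $G$ is a connected simple plane graph, invariant under the translations in $\mathbb Z^2$, with finitely many orbits of vertices and edges. Its edges carry invariant weights $\omega_e>0$. An object is *periodic* if it is invariant under a subgroup of $\mathbb Z^2$ of finite index. We assume that every edge lies in a periodic perfect matching.

For a finite weighted graph $\Gamma$, let $M(\Gamma)$ be the total weight of its perfect matchings. For a finite vertex set $D$ of $G$, put $M(D)=M(G[D])$. The number of finite components of $G-S$ of odd order is denoted by $\operatorname{odd}(G-S)$.

Let $P$ be a random perfect matching of $G$. For a finite vertex set $Q$, let $\mathcal F_Q$ be the $\sigma$-field generated by the edges of $P$ not contained in $Q$. The law of $P$ is a *Gibbs measure* if, for every $Q$ and given $\mathcal F_Q$, the remaining vertices are matched with probability proportional to weight. Periodic Gibbs measures exist, as limits of the weighted measures on the tori $T_n=G/n\mathbb Z^2$. The problem is to determine all of them.

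For bipartite graphs a matching has a height function, and the answer is known.

**Proposition 1.1** (Sheffield [20]; see also [13]). *If $G$ is bipartite, there is exactly one ergodic Gibbs measure for each mean slope in the interior of the Newton polygon.*

A second known case comes from the Ising model.

**Proposition 1.2** (Aizenman [1], Higuchi [10]). *Every Gibbs state of the homogeneous Ising ferromagnet on $\mathbb Z^2$ is a mixture of the plus state and the minus state.*

Fisher's correspondence [8] turns this into a uniqueness theorem for one non-bipartite dimer model. Raoufi [19] treated invariant states of ferromagnets on amenable transitive graphs. Li [17] studied the dimer models coming from periodic ferromagnets, and gave a uniqueness statement for a class of non-bipartite graphs. For the triangular lattice with weights of small period, see [7, 21, 23].A general non-bipartite graph has neither a height function nor the monotonicity of a ferromagnet, and no counterpart of Proposition 1.1 seems to be known. Even its spectral curve is poorly understood [2, 15].

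One tool that does not need a bipartition is graphical condensation. Building on Kuo [16] and on a lemma of Ciucu [5], Yan, Yeh and Zhang [24] join a plane graph to its mirror image at vertices of one face. The matchings of the doubled graph split into products of two vertex-deleted counts. This gives identities for deleted vertices, and from them identities for deleted edges, such as the following.

**Proposition 1.3** (Yan, Yeh and Zhang [24]). *Let $e_1=a_1b_1$ and $e_2=a_2b_2$ be disjoint edges on one face of a finite plane graph $\Gamma$ of even order, with $a_1,b_1,a_2,b_2$ in cyclic order. Then*
$$
\begin{aligned}
&M(\Gamma)M(\Gamma-e_1-e_2)-M(\Gamma-e_1)M(\Gamma-e_2)\\
&\quad=\omega_{e_1}\omega_{e_2}\big[M(\Gamma-a_1-b_2)M(\Gamma-a_2-b_1)-M(\Gamma-a_1-a_2)M(\Gamma-b_1-b_2)\big].
\end{aligned}
$$

We use a regularized Kasteleyn determinant, which can be read as a similar doubling with the two copies joined at every vertex. Each boundary condition then appears as one term of a single sum of squares, and an inequality for reweighted edges controls all boundary conditions at once.

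Call $G$ *essentially bipartite* if it has a nonempty periodic independent set $S$ such that the components of $G-S$ are finite, have odd order, and are as numerous per period as the vertices of $S$. Contracting these components gives a bipartite graph. For example, the honeycomb lattice with each black vertex replaced by a triangle is essentially bipartite. The triangular lattice is not, since deleting an independent set leaves it connected.

Our main result (Theorems 5.1 and 5.2) is that **$G$ has exactly one periodic Gibbs measure if and only if it is not essentially bipartite**. This holds for all weights, including critical ones, and the measure is given by an explicit Pfaffian formula.

In Section 2 we prove this inequality. In Section 3 we show that any two boundary conditions can be joined across a thin annulus. In Section 4 we prove that the inverse Kasteleyn symbol is integrable. Section 5 contains the main theorems and Section 6 the applications.

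## 2. Reweighting edges in the doubled graph

After passing to a sublattice and rescaling, we may fix $\mathbb Z^2$-invariant perfect matchings $P_1,\dots,P_r$ that together contain every edge. A period then has an even number of vertices. Hence $G$ has an invariant *Kasteleyn orientation*, in which every face is the right-hand face of an odd number of edges [11, 15]. Put $K(u,v)=-K(v,u)=\omega_e$ if $e$ is directed from $u$ to $v$, and $K(u,v)=0$ for non-adjacent vertices. A subscript $D$ denotes a principal submatrix.

The *cells* of $G$ are its vertices, open edges and open faces. Let $\Phi$ be a finite union of cells. Write $v(\Phi)$ for its number of vertices, and $\chi(\Phi)$ for its number of vertices minus edges plus faces. Let $c(\Phi)$ count the edges $e$ such that exactly one of $e$ and its right-hand face lies in $\Phi$.

**Lemma 2.1** (Kasteleyn [11]).

(1) *$v(\Phi)+c(\Phi)\equiv\chi(\Phi)\pmod 2$.*

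(2) *If $D$ is the vertex set of finitely many edges of a perfect matching $P$ of $G$, then $\det K_D=M(D)^2$, for any positive weights.*

**Proof.** The number of faces in $\Phi$ has the parity of the number of edges whose right-hand face is in $\Phi$. This gives (1). A $P$-alternating cycle encloses an even number of vertices, so by (1) it has an odd number of clockwise edges. This is the usual criterion for (2); see [18, Section 8.3]. ∎

Let $F$ be a finite set of edges $e=u_ev_e$, and let $t\in\mathbb R^F$. Let $\Delta_t$ be the skew matrix with entries $\Delta_t(u_e,v_e)=t_eK(u_e,v_e)$. Adding $\Delta_t$ to $K$ multiplies each $\omega_e$ by $1+t_e$. For a skew matrix $A$ put
$$
g_A(t)=\sum_{\{e_1,\dots,e_m\}\subseteq F}\ \prod_{i=1}^m t_{e_i}K(u_{e_i},v_{e_i})\cdot\operatorname{Pf}(A^T)_{u_{e_1},v_{e_1},\dots,u_{e_m},v_{e_m}} .
$$
This polynomial has degree at most one in each variable, and $g_A(0)=1$. The next lemma is the expansion of the Pfaffian of a sum, and it underlies Kenyon's formula for local statistics.

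**Lemma 2.2** (see [12, 22]). *$\det(I+A\Delta_t)=g_A(t)^2$.*

For a finite plane graph, with $A=K^{-1}$ and two edges of one face, the identity expressing the reweighted count through $g_A$ is Proposition 1.3. We need a version for many groups of edges that is uniform in the boundary condition. Below, $\|\cdot\|$ is the operator norm and $\|\cdot\|_2$ is the Frobenius norm.

**Theorem 2.3.** *Let $K$ be the skew adjacency matrix of a finite oriented weighted graph $\Gamma$. Let $\varepsilon>0$ and $B=(K+\varepsilon I)^{-1}$. Let $U_x$, $x\in X$, be disjoint vertex sets, and let $B_{xy}$ be the corresponding blocks of $B$. Let $\Delta=\sum_x\Delta_x$, where $\Delta_x$ is a real skew matrix supported on $U_x$, with $\|\Delta_x\|\le1$ and $\|B_{xx}\Delta_x\|\le\frac12$. Then for every vertex set $D$,*
$$
\begin{aligned}
\log\det(K+\Delta)_D\le{}&|V(\Gamma)\setminus D|\log\tfrac1\varepsilon+\log\det(K+\varepsilon I)\\
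&+\sum_x\log\det(I+B_{xx}\Delta_x)+2\sum_{x\ne y}\|B_{xy}\|_2^2 .
\end{aligned}\tag{1}
$$

**Proof.** Put $K'=K+\Delta$. Take two copies of the graph of $K'$, the second with its orientation reversed. Join each vertex to its copy by a rung of weight $\varepsilon$. Sorting the matchings of the doubled graph by the set $Z$ of rungs used, we have
$$
\left|\operatorname{Pf}\begin{pmatrix}K'&\varepsilon I\\-\varepsilon I&-K'\end{pmatrix}\right|
=\det(K'+\varepsilon I)=\sum_{Z\subseteq V(\Gamma)}\varepsilon^{|Z|}\big(\operatorname{Pf}K'_{V(\Gamma)\setminus Z}\big)^2. \tag{2}
$$
The first equality follows by squaring, and the second is the expansion in principal minors. All terms are nonnegative, and we keep only the term $Z=V(\Gamma)\setminus D$.

Next,
$$
\det(K'+\varepsilon I)=\det(K+\varepsilon I)\,\det\big(\delta_{xy}I+B_{xy}\Delta_y\big)_{x,y\in X}.
$$
Factoring out the diagonal blocks leaves a matrix $I+Y$ with $Y_{xx}=0$ and $\|Y_{xy}\|_2\le2\|B_{xy}\|_2$. Since $\log s\le s-1$ and $\operatorname{tr}Y=0$,
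$$
\log|\det(I+Y)|\le\tfrac12\operatorname{tr}\big((I+Y)^T(I+Y)-I\big)=\tfrac12\|Y\|_2^2 .
$$
This proves (1). ∎

**Remark 1.** If $\Gamma$ is plane, has a Kasteleyn orientation, and the rungs are confined to its outer face, then the terms of (2) are $\varepsilon^{|Z|}M(\Gamma-Z)^2$. This is the kind of decomposition used in [24]. With rungs everywhere the doubled graph is no longer plane, but the terms are still squares.

## 3. Joining boundary conditions

We use Tutte's theorem [18] in the following form. If a finite graph $\Gamma$ of even order has no perfect matching, then $\operatorname{odd}(\Gamma-S)\ge|S|+2$ for some vertex set $S$. A graph is *factor-critical* if deleting any one vertex leaves a graph with a perfect matching.

**Theorem 3.1.** *If $G$ is not essentially bipartite, there is $\gamma>0$ such that*
$$
\operatorname{odd}(G-S)\le(1-\gamma)|S|\quad\text{for every finite vertex set }S. \tag{3}
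$$

**Proof.** Call a nonempty independent set $S$ a *barrier* if every component of $G-S$ is finite, is factor-critical, and is left by exactly one edge of each $P_j$. Such a component is left by at most $r$ edges. Its size is therefore bounded by a constant, since $G$ is quasi-isometric to $\mathbb Z^2$.

**Claim 1.** *If (3) fails for every $\gamma>0$, then a barrier exists.*

Take nonempty finite sets $S_n$ with $\operatorname{odd}(G-S_n)\ge(1-1/n)|S_n|$. Suppose a finite odd component $X$ is not factor-critical. By Tutte's theorem there is a nonempty $Z\subseteq X$ with $\operatorname{odd}(X-Z)\ge|Z|+1$. Adding $Z$ to $S_n$ preserves the inequality. So we may assume that all finite odd components are factor-critical.

For each $j$ and each finite odd component, mark one edge of $P_j$ leaving it. Call $s\in S_n$ *good* if, for every $j$, its edge in $P_j$ is marked for $j$. At most $r|S_n|/n$ vertices of $S_n$ are not good. Every edge at a good vertex leads to a finite odd component, and each such component has at most $r$ good neighbours.

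Call a good vertex *very good* if the components adjacent to it have only good neighbours. These components are left by exactly one edge of each $P_j$. By the preceding counts, all but $O(|S_n|/n)$ vertices of $S_n$ are very good.

Hence there are $s_n\in S_n$ and $\rho_n\to\infty$ such that every vertex of $S_n$ within distance $\rho_n$ of $s_n$ is very good. Translate $s_n$ into a fixed period and take a pointwise limit of the sets $S_n$ along a subsequence. Since $G$ is connected, the limit is a barrier.

**Claim 2.** *Two barriers $S,S'$ with a common vertex are equal.*

The argument is the one behind the Kotzig–Lovász partition [18]. Let $u\in S\cap S'$ and let $ux$ be an edge, say of $P_j$. Let $X$ and $X'$ be the components of $G-S$ and $G-S'$ containing $x$.

For $y\in X$, superpose $P_j$ with a perfect matching of $X-y$. This gives a $P_j$-alternating path $u,x,\dots,y$ whose first and last edges are in $P_j$. Whenever this path leaves $S'$, it enters a component of $G-S'$ by the only edge of $P_j$ leaving that component. So it can return to $S'$ only by an edge outside $P_j$, and $y\notin S'$.

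Thus $X\subseteq X'$, and by symmetry $X=X'$. All neighbours of $X$ then lie in $S\cap S'$. Repeating the argument along paths of $G$ gives $S=S'$.

Every barrier meets every ball of a fixed radius. By Claim 2 there are finitely many barriers. Translations permute them, so each is periodic. The matching $P_1$ pairs the vertices of a barrier with the components of its complement. Hence, if a barrier exists, $G$ is essentially bipartite. The theorem follows from Claim 1. ∎

Let $Q_L$ be the set of vertices in $[-L,L]^2$. For a perfect matching $P$ of $G$, let $D_L(P)$ be the set of vertices covered by the edges of $P$ contained in $Q_L$.

**Theorem 3.2.** *Suppose $G$ is not essentially bipartite and $L$ is large. For any perfect matchings $P,P'$ of $G$, the set*
$$
U=D_L(P)\setminus D_{L-\sqrt L}(P')
$$
*induces a graph with a perfect matching.*

**Proof.** The set $U$ has even size. Suppose the statement fails, and take $S\subseteq U$ with $\operatorname{odd}(G[U]-S)\ge|S|+2$.

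The faces of $G$ have bounded diameter. So there are disjoint cycles $C_{-m},\dots,C_m$ of $G$ around the origin, nested from the inside outwards, with $m$ of order $\sqrt L$. We choose them in the middle third of the annulus between the two squares. Let $s_j$ be the number of vertices of $S$ on or between $C_{-j}$ and $C_j$. Let $n_j$ be the number on these two cycles.

For $j\ge1$ we sort the odd components of $G[U]-S$ into three classes.

* A component strictly inside $C_{-j}$ is left by an edge of $P'$. This edge ends in $U$, hence in $S$. A component strictly outside $C_j$ is likewise joined to $S$ by an edge of $P$. Together these components number at most $|S|-s_j+n_j$.
* The components strictly between the two cycles number at most $(1-\gamma)s_j$, by (3).
* At most $n_j+2$ components meet the two cycles.

Adding, we get $\gamma s_j\le2n_j\le2(s_j-s_{j-1})$.

If $S$ missed $C_0$, the count in the first class, applied to $C_0$ alone, would give at most $|S|+1$ odd components in all. So $s_0\ge1$, and therefore $s_m\ge(1+\gamma/2)^m$. This contradicts $|S|=O(L^2)$. ∎

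## 4. Null vectors

In this section $G$ is not essentially bipartite.

Let $f$ be a real function on the vertices with $Kf=0$. Then $K(u,v)f(u)f(v)$ is an antisymmetric flow without divergence. So there is a *potential* $H_f$ on the faces such that, for an edge traversed from $u$ to $v$,
$$
H_f(\text{left face})-H_f(\text{right face})=K(u,v)f(u)f(v).
$$
Potentials of this kind appear in [14] for bipartite graphs and in [4] for the Ising model.

**Theorem 4.1.** *If the support of $f$ meets every ball of some fixed radius, then $H_f$ does not attain its supremum.*

**Proof.** Reversing all edges at a vertex preserves the Kasteleyn condition. Doing so wherever $f<0$, we may assume $f\ge0$. Then $H_f$ is at least as large on the left of each directed edge as on its right. Call a vertex a *zero* if $f$ vanishes there.

Suppose the supremum is attained. Let $R$ be a component, in the dual graph, of the set of faces where it is attained. We note three facts.

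* If the right-hand face of an edge is in $R$, so is its left-hand face.
* An edge with both sides in $R$ has a zero as an endpoint.
* If one face at a zero is in $R$, then all faces at that zero are in $R$.

Every face is the right-hand face of some edge, so every face of $R$ has a zero on its boundary.

Let $R_n$ be the ball of radius $n$ in $R$ about a fixed face. A *cut edge* is an edge between $R_n$ and $R\setminus R_n$, and $\beta$ is the number of cut edges. Let $\Omega$ consist of the faces of $R_n$, the edges with both sides in $R_n$, and the zeros with all their faces in $R_n$. It is a connected open set.

Let $Y$ be the set of zeros that lie on a face of $R_n$ but not in $\Omega$. Each is an endpoint of a cut edge, so $|Y|\le2\beta$. Conversely, every cut edge has an endpoint in $Y$.

A *spoke* is an edge from a vertex of $\Omega$ to the support of $f$. Let $W$ be the set of vertices of $\Omega$ that have a spoke. Since $(Kf)(w)=0$, each $w\in W$ has an incoming spoke and an outgoing spoke, and we choose one of each.

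Remove $W$ and the chosen spokes from $\Omega$, and call the components of what remains *regions*. Call the bounded components of $\mathbb R^2\setminus\Omega$ *holes*, and let $h$ be their number. Since $\Omega$ is connected, each hole has $\chi=1$, and $\chi(\Omega)=1-h$. Each region is a connected open set, so it has $\chi\le1$. Counting cells gives
$$
1-h=|W|-2|W|+\sum_{\text{regions }\Phi}\chi(\Phi). \tag{4}
$$

**Claim 1.** *The vertices of a hole $X$ that misses $Y$ form an odd component of $G-(W\cup Y)$.*

The hole contains no cut edge. So the right-hand face of each of its edges lies in $X$, and $c(X)=0$. By Lemma 2.1, $v(X)$ is odd. An edge leaving $X$ lies in $\Omega$, and its end in $X$ is in the support. Its other end is therefore a zero, which belongs to $W\cup Y$.

**Claim 2.** *All but at most $\beta$ of the regions with $\chi=1$ contain an odd component of $G-(W\cup Y)$.*

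Discard the regions that contain the right-hand face of a cut edge. For any other region $\Phi$, the edges counted by $c(\Phi)$ are chosen spokes. The two chosen spokes at $w$ form a directed path, so they have the same region on their right. Hence $c(\Phi)$ is even, and $v(\Phi)$ is odd by Lemma 2.1. The vertices of $\Phi$ have all their neighbours in $\Phi\cup W\cup Y$, which proves the claim.

By (4), the two claims and (3),
$$
|W|\le\operatorname{odd}\big(G-(W\cup Y)\big)+|Y|+\beta\le(1-\gamma)(|W|+|Y|)+|Y|+\beta .
$$
Thus $\gamma|W|\le5\beta$.

Finally, start from a zero on a face of $R_n$ and follow a shortest path to the support. This path has bounded length and meets $W\cup Y$. So $|R_n|=O(|W|+|Y|)=O(\beta)$. Since $\beta=O(|R_{n+1}|-|R_n|)$, the numbers $|R_n|$ grow exponentially. This contradicts $|R_n|=O(n^2)$. ∎

Identify vertices with their positions in the plane. For $k\in\mathbb R^2$, let $K(k)$ be the matrix by which $K$ acts on the functions $e^{ik\cdot v}\phi(v)$ with $\phi$ invariant under $\mathbb Z^2$. It is skew-Hermitian. Up to unitary conjugation it depends only on $k$ modulo $2\pi\mathbb Z^2$. The sign $\int$ denotes the average over $k\in[-\pi,\pi]^2$.

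**Lemma 4.2** (Brickman [3]). *The image of the unit sphere of $\mathbb R^d$, $d\ge3$, under a pair of real quadratic forms is convex.*

**Theorem 4.3.** *Either $K(k)$ is invertible for all $k$, or it is singular at exactly one point $k_0$ modulo $2\pi\mathbb Z^2$. In the second case $k_0\in\pi\mathbb Z^2$, and for small $\xi$,*
$$
\|K(k_0+\xi)^{-1}\|=O(|\xi|^{-1}),\qquad|\det K(k_0+\xi)|\ge c|\xi|^2
$$
*with $c>0$. In both cases $\int\|K(k)^{-1}\|<\infty$.*

**Proof.** A *wave* is a function $F(v)=e^{ik\cdot v}\phi(v)$ with $K(k)\phi=0$. Let $\mathcal N$ be the space of real functions that are finite sums of waves, and suppose $\mathcal N\neq0$. For a finite sum of waves $F$, let $|F|^2$ and $J(F)\in\mathbb R^2$ be the means per period of
$$
\sum_u|F(u)|^2\qquad\text{and}\qquad\sum_u\sum_vK(u,v)\overline{F(u)}F(v)\,(v-u).
$$
Both are the sums of their values at $\operatorname{Re}F$ and $\operatorname{Im}F$. For a wave, direct differentiation gives
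$$
\langle\phi,\nabla(iK(k))\phi\rangle=-J(F). \tag{5}
$$
Let $\Sigma$ be the unit sphere of $\mathcal N$.

**Claim 1.** *$0\notin J(\Sigma)$.*

Suppose $f\in\Sigma$ and $J(f)=0$. The flow of $f$ is a finite sum of divergence-free flows, each multiplied under translation by a unitary character of $\mathbb Z^2$. If the character is nontrivial, a suitable additive constant makes the potential transform by the same character. The flow with trivial character has homology class $J(f)/2=0$ on the torus, so its potential is periodic. Hence $H_f$ is bounded.

Choose translates of $f$ for which the value of the potential at a fixed face tends to $\sup H_f$. A subsequence converges to some $f'\in\Sigma$ whose potential attains its supremum. The averages of $f'^2$ over large squares converge uniformly to a positive number. So the support of $f'$ meets every large ball, contrary to Theorem 4.1.

**Claim 2.** *The convex hull of $J(\Sigma)$ contains $0$.*

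The values of $J$ on waves of norm one form a compact subset of this convex hull. If the claim fails, some $\xi\in\mathbb Z^2$ therefore has $\xi\cdot J>0$ on all nonzero waves. Follow the line $k_0+s\xi$ through a singular point $k_0$. By (5), the singular points on this line are isolated, and the signature of $iK$ drops at each of them. This is impossible, since the spectrum has period $2\pi$ in $s$.

Suppose $\dim\mathcal N\ge3$. By Claim 2 and Carathéodory's theorem, $0$ is a convex combination of values of $J$ on the unit sphere of a three-dimensional subspace. Lemma 4.2 then contradicts Claim 1. So $\dim\mathcal N\le2$.

A wave $F$ with $k\notin\pi\mathbb Z^2$ would give $\mathcal N=\{\operatorname{Re}(zF):z\in\mathbb C\}$. Then $J$ would be constant on $\Sigma$, contrary to the two claims. At a point of $\pi\mathbb Z^2$, the matrix $K(k)$ is conjugate to a real skew matrix of even order, so its kernel has even dimension. Hence there is just one singular point $k_0$, it lies in $\pi\mathbb Z^2$, and its kernel is the complexification of the plane $\mathcal N$.

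The image $J(\Sigma)$ of a circle under a quadratic map is an ellipse, a segment or a point. By the two claims it is an ellipse with $0$ strictly inside. So for each $\xi\ne0$ the binary form $\xi\cdot J$ takes both signs, and is therefore nondegenerate. By (5), the Schur complement of $iK(k_0+\xi)$ onto the kernel is $-\xi\cdot J+O(|\xi|^2)$. The estimates follow. ∎

**Remark 2.** This shape of the singular set is the one conjectured in [15]. Here it is a step towards Theorem 5.1, where it is used only through integrability and the following corollary.

**Corollary 4.4.** *Uniformly over all perfect matchings $P$ of $G$,*
$$
2\log M(D_L(P))\ge4L^2\int\log|\det K(k)|-o(L^2). \tag{6}
$$

**Proof.** Put $L'=L-\sqrt L$. Take an even $n=2L'+O(1)$ such that $G[Q_{L'}]$ is an induced subgraph of $T_n$.

The matrix $K$ with antiperiodic boundary conditions on $T_n$ is real and skew, and its Pfaffian has modulus at most $M(T_n)$. Its determinant is the product of $\det K(k)$ over the grid $\big((\pi,\pi)+2\pi\mathbb Z^2\big)/n$. This grid stays at distance at least $\pi/n$ from $\pi\mathbb Z^2$. By Theorem 4.3 the Riemann sums of $\log|\det K|$ converge, so
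$$
2\log M(T_n)\ge n^2\int\log|\det K|-o(n^2).
$$

Sort the matchings of $T_n$ by their edges not contained in $Q_{L'}$. There are $e^{O(L)}$ classes, so some periodic matching $P'$ has $M(D_{L'}(P'))\ge e^{-O(L)}M(T_n)$. By Theorem 3.2, $M(D_L(P))\ge e^{-O(L^{3/2})}M(D_{L'}(P'))$. ∎

## 5. Gibbs measures

Suppose $G$ is not essentially bipartite. By Theorem 4.3 we may define
$$
A(u,v)=\int e^{ik\cdot(u-v)}\big(K(k)^{-1}\big)_{uv}.
$$
Let $A_\varepsilon=(K+\varepsilon I)^{-1}$, acting on $\ell^2(V(G))$. Since $\|(K(k)+\varepsilon I)^{-1}\|\le\|K(k)^{-1}\|$, the entries of $A_\varepsilon$ are bounded by $\int\|K(k)^{-1}\|$ and tend to those of $A$ as $\varepsilon\to0$. In particular, $A$ is real and skew, and it does not change when the lattice is replaced by a sublattice.

**Theorem 5.1.** *If $G$ is not essentially bipartite, it has exactly one periodic Gibbs measure $\mu$. This measure is tail trivial, and for distinct edges $e_i=u_iv_i$,*
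$$
\mu(e_1,\dots,e_m\in P)=\prod_{i=1}^mK(u_i,v_i)\cdot\operatorname{Pf}(A^T)_{u_1,v_1,\dots,u_m,v_m}. \tag{7}
$$

**Proof.** Let $\mu$ be a periodic Gibbs measure, with expectation $\mathbb E$. Passing to a sublattice, we assume that $\mu$ is $\mathbb Z^2$-invariant. Let $\mathcal T=\bigcap_Q\mathcal F_Q$ be the tail $\sigma$-field.

Fix a finite edge set $F$, with vertex set $U$. Choose $\tau\in(0,1)$ so small that, whenever all $|t_e|\le\tau$, we have $\|\Delta_t\|\le1$, and $\|B\Delta_t\|\le\frac12$ for every matrix $B$ on $U$ with entries bounded by $1+\int\|K(k)^{-1}\|$. By Lemma 2.2, $g_A(t)>0$ for such $t$. Put
$$
\Psi_x=\prod_{e\in F}\big(1+t_e\mathbf 1_{\{e+x\in P\}}\big)\quad(x\in\mathbb Z^2),\qquad g(t)=\mathbb E[\Psi_0\mid\mathcal T].
$$

**Claim.** *For each $t\in\{-\tau,\tau\}^F$, almost surely $g(t)\le g_A(t)$.*

The claim implies the theorem. Indeed, $g-g_A$ has degree at most one in each variable and vanishes at $0$. So its values at the points of $\{-\tau,\tau\}^F$ have mean zero. By the claim all these values vanish, and hence $g=g_A$. Comparing coefficients gives (7), even conditionally on $\mathcal T$. This proves uniqueness and tail triviality.

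To prove the claim, let $E$ be the tail event $\{g(t)>g_A(t)\}$, and let $E_x$ be the corresponding event for $F+x$. We will reweight a sparse set of translates of $F$ on which $E_x$ holds, and estimate the effect in two ways.

Fix a large integer $N$, put $\varepsilon=N^{-2}$, and take $L$ much larger than $N$. Choose $n=2L+O(1)$ such that $G[Q_L]$ is an induced subgraph of $T_n$. Let $K_n$ be the matrix of $T_n$, and let $B=(K_n+\varepsilon I)^{-1}$. Write $B_{xy}$ for the block of $B$ on $(U+x)\times(U+y)$. With $\sigma$ running over the singular values of $K(k)$, put
$$
a(\varepsilon)=\frac1\varepsilon\int\sum_\sigma\log\Big(1+\frac{\varepsilon^2}{\sigma^2}\Big),\qquad b(\varepsilon)=\int\sum_\sigma\frac{\varepsilon}{\sigma^2+\varepsilon^2}.
$$
In both expressions the term for $\sigma$ is at most $1/\sigma$ and tends to $0$ with $\varepsilon$. By Theorem 4.3 and dominated convergence, $a(\varepsilon)\to0$ and $b(\varepsilon)\to0$.

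*Choice of sites.* Consider the squares of side $N$ that are centred at points of $N\mathbb Z^2$ and contained in $[-L,L]^2$. Their number is $q\sim4L^2/N^2$. In each square choose a lattice point uniformly and independently within sup-distance $N/4$ of the centre. Let $X_0$ be the set of chosen points.

Each lattice point is chosen with probability $O(N^{-2})$. Moreover, for every vertex $u$,
$$
\sum_vB(u,v)^2=(\varepsilon^2I-K_n^2)^{-1}(u,u)\le\frac{b(\varepsilon)}{\varepsilon}+o(1)\qquad(n\to\infty).
$$
So we can fix a choice of $X_0$ for which
$$
\sum_{x\ne y\in X_0}\|B_{xy}\|_2^2\le Cq\,\big(b(\varepsilon)+o(1)\big), \tag{8}
$$
with $C$ independent of $N$ and $L$.

Let $X=\{x\in X_0:E_x\text{ holds}\}$ and $D=D_L(P)$. Both are $\mathcal F_{Q_L}$-measurable. Let $M'(D)$ be the total weight of the perfect matchings of $G[D]$ after the weight of $e+x$ is multiplied by $1+t_e$, for all $e\in F$ and $x\in X$.

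*Lower estimate.* By the Gibbs property,
$$
\frac{M'(D)}{M(D)}=\mathbb E\Big[\prod_{x\in X}\Psi_x\ \Big|\ \mathcal F_{Q_L}\Big].
$$
The sets $Q_{N/5}+x$, $x\in X_0$, are disjoint. Given all edges of $P$ not contained in one of these sets, the matchings inside them are independent. Put $g_N=\mathbb E[\Psi_0\mid\mathcal F_{Q_{N/5}}]$. Jensen's inequality and translation invariance give
$$
\mathbb E\log\frac{M'(D)}{M(D)}\ge q\,\mathbb E[\mathbf 1_E\log g_N]. \tag{9}
$$

*Upper estimate.* As $n\to\infty$, the block $B_{xx}$, which does not depend on $x$, tends to $(A_\varepsilon)_U$. So Theorem 2.3 applies to $\Gamma=T_n$, with $\Delta_x$ the translate of $\Delta_t$ for $x\in X$. By Lemma 2.1, the left side of (1) is $2\log M'(D)$. Also $|V(T_n)\setminus D|=O(L)$, and
$$
n^{-2}\log\det(K_n+\varepsilon I)\longrightarrow\int\log|\det K(k)|+\tfrac12\varepsilon\,a(\varepsilon).
$$

Subtract (6) from (1), take expectations, and use (8), (9) and $\mathbb E|X|=q\mu(E)$. Dividing by $q$ and letting $L\to\infty$, we obtain
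$$
2\,\mathbb E[\mathbf 1_E\log g_N]\le\tfrac12a(\varepsilon)+\mu(E)\log\det(I+A_\varepsilon\Delta_t)+2C\,b(\varepsilon).
$$

Now let $N\to\infty$. The variables $g_N$ stay between two positive constants, and they tend to $g(t)$ by backward martingale convergence. By Lemma 2.2,
$$
\mathbb E[\mathbf 1_E\log g(t)]\le\mu(E)\log g_A(t).
$$
By the definition of $E$, this forces $\mu(E)=0$. ∎

The converse is the familiar tilting construction for bipartite graphs [6, 13].

**Theorem 5.2.** *If $G$ is essentially bipartite, it has more than one periodic Gibbs measure.*

**Proof.** Let $S$ be as in the definition. We may assume that $S$ is $\mathbb Z^2$-invariant. By counting, every perfect matching of a large torus $T_n$ pairs the vertices of $S$ with the components of its complement.

Choose invariantly a point $p(X)$ in each component $X$ of $G-S$. Put $d(e)=p(X)-s$ for an edge from $s\in S$ to $X$, and $d(e)=0$ for all other edges. The *flux* of a matching $P$ of $T_n$ is $\varphi(P)=n^{-2}\sum_{e\in P}d(e)$. For large $n$, it is unchanged when $P$ is rearranged inside a fixed finite set.

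**Claim.** *Two periodic perfect matchings $P',P''$ have different fluxes.*

Contract the components and pass to the quotient by $\mathbb Z^2$. In the resulting bipartite multigraph, the average of $P_1,\dots,P_r$ is a fractional perfect matching that is positive on every edge. Since $G$ is connected, there is a closed walk with nonzero homology class. Alternately adding and subtracting a small number along this walk changes the flux. By Birkhoff's theorem, two perfect matchings of the multigraph therefore have different fluxes. They lift to $G$: every edge $sx$ with $x\in X$ lies in some $P_j$, so $X-x$ has a perfect matching.

For $z\in\mathbb R^2$, give $T_n$ the weights $\omega_ee^{z\cdot d(e)}$. Let $Z_n(z)$ be the partition function and $\mathbb E_z$ the expectation. Local rearrangements preserve the flux, so every limit of these measures is a periodic Gibbs measure for the original weights. By convexity of $\log Z_n$,
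$$
\mathbb E_z[z\cdot\varphi]\ge n^{-2}\log\frac{Z_n(z)}{Z_n(0)}\ge z\cdot\varphi(P')-C,
$$
where $C$ is independent of $z$ and $n$. Similarly, $\mathbb E_{-z}[z\cdot\varphi]\le z\cdot\varphi(P'')+C$. If $z$ is a large multiple of $\varphi(P')-\varphi(P'')$, the limits for $z$ and $-z$ have different mean fluxes. ∎

## 6. Large regions and Ising models

In a large bipartite region such as the Aztec diamond, the boundary imposes different local statistics on different macroscopic parts [6]. We first show that this requires essential bipartiteness. Write $\partial D$ for the set of vertices of $D$ with a neighbour outside $D$.

**Corollary 6.1.** *Suppose $G$ is not essentially bipartite. Let $D_j$ be finite vertex sets with $M(D_j)>0$ and $|\partial D_j|/|D_j|\to0$. Let $\mu_j$ be the weighted measure on the perfect matchings of $G[D_j]$. Then for every nonempty finite edge set $F$,*
$$
\frac1{|D_j|}\sum_{x:\,F+x\subseteq G[D_j]}\big|\mu_j(F+x\subseteq P)-\mu(F\subseteq P)\big|\longrightarrow0 .
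$$

**Proof.** Choose $x$ uniformly among the terms of the sum, and translate $\mu_j$ by $-x$. Along a subsequence this random measure converges in law to a random measure $\nu$. Since $|\partial D_j|/|D_j|\to0$, the measure $\nu$ is almost surely a Gibbs measure, and its law is $\mathbb Z^2$-invariant. Its mean is therefore $\mu$, by Theorem 5.1. A tail trivial Gibbs measure is extreme [9, Theorem 7.7], so $\nu=\mu$ almost surely. ∎

**Corollary 6.2.** *Consider the Ising model in zero field on a periodic plane graph, with periodic couplings $J_e\in\mathbb R$ of arbitrary signs. All its periodic Gibbs states agree on the observables that are invariant under the global spin flip.*

**Proof.** By adding spins and edges of coupling zero, we may assume that the graph is a simple periodic triangulation. Following Fisher [8], replace each vertex of the dual cubic graph by a triangle, and call the result $G$. Give the edge dual to $e$ the weight $e^{2J_e}$, and give the triangle edges weight $1$.

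A spin configuration determines the unique perfect matching of $G$ that contains the edge dual to $e$ exactly when the two spins of $e$ agree. This is a bijection up to the global flip, and it carries Gibbs states to Gibbs measures. Every edge of $G$ lies in a periodic perfect matching.

Every periodic matching comes from a periodic spin configuration, after doubling the period if necessary. On a large torus this configuration is reached from the constant one by flipping single spins, and each flip is a local rearrangement. If $G$ were essentially bipartite, all periodic matchings would thus have the same flux. This contradicts the claim in the proof of Theorem 5.2. So Theorem 5.1 applies. ∎

**Remark 3.** Theorem 5.1 concerns periodic Gibbs measures. Whether a graph that is not essentially bipartite can carry a non-periodic Gibbs measure is not decided here.

## References

[1] M. Aizenman, Translation invariance and instability of phase coexistence in the two dimensional Ising system, Comm. Math. Phys. 73 (1980), 83–94.

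[2] V. Bošković, Newton polygons for the non-bipartite dimer model, arXiv:2607.07503.

[3] L. Brickman, On the field of values of a matrix, Proc. Amer. Math. Soc. 12 (1961), 61–66.

[4] D. Chelkak and S. Smirnov, Universality in the 2D Ising model and conformal invariance of fermionic observables, Invent. Math. 189 (2012), 515–580.

[5] M. Ciucu, Enumeration of perfect matchings in graphs with reflective symmetry, J. Combin. Theory Ser. A 77 (1997), 67–97.

[6] H. Cohn, R. Kenyon and J. Propp, A variational principle for domino tilings, J. Amer. Math. Soc. 14 (2001), 297–346.

[7] P. Fendley, R. Moessner and S. L. Sondhi, Classical dimers on the triangular lattice, Phys. Rev. B 66 (2002), 214513.

[8] M. E. Fisher, On the dimer solution of planar Ising models, J. Math. Phys. 7 (1966), 1776–1781.

[9] H.-O. Georgii, Gibbs Measures and Phase Transitions, de Gruyter, 1988.

[10] Y. Higuchi, On the absence of non-translation invariant Gibbs states for the two-dimensional Ising model, in Random Fields (Esztergom, 1979), North-Holland, 1981, 517–534.

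[11] P. W. Kasteleyn, Graph theory and crystal physics, in Graph Theory and Theoretical Physics, Academic Press, 1967, 43–110.

[12] R. Kenyon, Local statistics of lattice dimers, Ann. Inst. H. Poincaré Probab. Statist. 33 (1997), 591–618.

[13] R. Kenyon, A. Okounkov and S. Sheffield, Dimers and amoebae, Ann. of Math. 163 (2006), 1019–1056.

[14] R. Kenyon and S. Sheffield, Dimers, tilings and trees, J. Combin. Theory Ser. B 92 (2004), 295–317.

[15] R. Kenyon, N. Sun and D. B. Wilson, On the asymptotics of dimers on tori, Probab. Theory Related Fields 166 (2016), 971–1023.

[16] E. H. Kuo, Applications of graphical condensation for enumerating matchings and tilings, Theoret. Comput. Sci. 319 (2004), 29–57.

[17] Z. Li, Critical temperature of periodic Ising models, Comm. Math. Phys. 315 (2012), 337–381.

[18] L. Lovász and M. D. Plummer, Matching Theory, North-Holland, 1986.

[19] A. Raoufi, Translation-invariant Gibbs states of the Ising model: general setting, Ann. Probab. 48 (2020), 760–777.

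[20] S. Sheffield, Random Surfaces, Astérisque 304 (2005).

[21] L. Shou, J. Shah, M. Lerner-Brecher, A. Aggarwal, A. Borodin and V. Galitski, Exactly solvable topological phase transition in a quantum dimer model, arXiv:2601.15377.

[22] J. R. Stembridge, Nonintersecting paths, Pfaffians, and plane partitions, Adv. Math. 83 (1990), 96–131.

[23] Y. Xu, Spectral gap, stability, and $\mathbb Z_2$ topological order for isotropic and anisotropic triangular-lattice quantum dimer models, arXiv:2612.02204.

[24] W. Yan, Y.-N. Yeh and F. Zhang, Graphical condensation of plane graphs: a combinatorial approach, Theoret. Comput. Sci. 349 (2005), 452–461.
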